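\documentclass{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\def\M{\mathcal{M}}
\def\oM{\overline{\mathcal{M}}}
\def\cC{\mathcal{C}}
\def\cA{\mathcal{A}}
\def\QQ{\mathbb{Q}}
\def\VV{\mathbb{V}}
\def\WW{\mathbb{W}}
\def\LL{\mathbb{L}}
\def\DR{\mathrm{DR}}
\def\ct{\mathrm{ct}}
\def\rt{\mathrm{rt}}
\def\gr{\mathrm{gr}}
\def\pr{\mathrm{pr}}
\def\Sym{\mathrm{Sym}}

\title{Uniqueness of the socle evaluations via trigonal and bielliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This note addresses the lowest-degree part of the Hain--Looijenga conjecture, which says that $\lambda_g$ and $\lambda_g\lambda_{g-1}$ are characterized by their vanishing on the boundary of $\oM_{g,n}$. We prove the statement for $\lambda_g$ in cohomology, for all $g$ and $n$, and among all classes, tautological or not. We disprove the statement for $\lambda_g\lambda_{g-1}$, both in the Chow ring and in cohomology, in every genus $g\geq 11$.
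\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The socle evaluations on the tautological rings of the moduli spaces $\M^{\ct}_{g,n}$ of curves of compact type and $\M^{\rt}_{g,n}$ of curves with rational tails are given by integration over $\oM_{g,n}$ against $\lambda_g$ and $\lambda_g\lambda_{g-1}$. These two classes belong to the ideals $R^*_c(\M^{\ct}_{g,n})$ and $R^*_c(\M^{\rt}_{g,n})$ of those classes in $R^*(\oM_{g,n})$ that vanish on all boundary divisors disjoint from the respective open set. The conjecture of Hain and Looijenga~\cite{HL}, as extended by Faber~\cite{Fab11}, predicts that they generate these ideals. In the lowest degrees this reads
\begin{align}
R^d_c(\M^{\ct}_{g,n})&=0 \ \text{ for } d<g, & R^g_c(\M^{\ct}_{g,n})&=\QQ\,\lambda_g; \label{eq:ct}\\
R^d_c(\M^{\rt}_{g,n})&=0 \ \text{ for } d<2g-1, & R^{2g-1}_c(\M^{\rt}_{g,n})&=\QQ\,\lambda_g\lambda_{g-1}. \label{eq:rt}
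\end{align}
In other words, each socle evaluation should be the only one of its kind. The earlier work closest to this question is the following:
\begin{itemize}
\item The socles are one-dimensional and the rings vanish above them, \cite{Loo95,FP,GV}. To deduce \eqref{eq:ct} and \eqref{eq:rt} one would need Poincar\'e duality for $R^*(\oM_{g,n})$.
\item This duality fails, and so does the full Hain--Looijenga conjecture, \cite{PT,Pet16,Can,CLS}. Pixton~\cite{Pix} found a class in $R^*_c(\M_{25})$ that is not a multiple of $\lambda_{25}\lambda_{24}$. Its degree is $60>2g-1$, so it does not affect \eqref{eq:rt}.
\item The pull-back $H^k(\oM_{g,n})\to H^k(\oM_{g-1,n+2})$ is injective if $g$ is large compared to $k$, \cite[Theorem 2.10]{AC}. The pull-back to the whole boundary is injective for $k<2g$ and for $k<2g-2+n$ if $g\geq2$, \cite{Har,CFP,MSS,BFP}. For $n\leq 2$ this stops just short of the degree of $\lambda_g$.
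\end{itemize}
We show that the two predictions have opposite fates. For all $g\geq1$ and all $n$ with $2g-2+n>0$ we prove that
\begin{align}\label{eq:main}
\ker\Big(H^k(\oM_{g,n})\to H^k(\oM_{g-1,n+2})\Big)=\begin{cases}0, & k<2g,\\ \QQ\,\lambda_g, & k=2g\end{cases}
\end{align}
(Corollary~\ref{cor:ct}). The new case is $k=2g$. This gives \eqref{eq:ct} in cohomology, and it extends the socle theorem for compact type to all algebraic cycles modulo homological equivalence. On the other hand, \eqref{eq:rt} is false for all $g\geq 11$ with $n\geq 2$, and for all even $g\geq 12$ with any $n\geq0$ (Corollary~\ref{cor:rt}).

The proof of \eqref{eq:main} combines the hard Lefschetz theorem with a relation for the double ramification cycles, which moves the problem to the trigonal locus. The counterexample uses Canning's idea~\cite{Can} of gluing a tautological class from genus two and detecting it by the bielliptic locus. The new point there is a class whose restrictions to the boundary vanish modulo rational equivalence. We do not decide whether homologically trivial classes can violate \eqref{eq:ct}, nor what happens to \eqref{eq:rt} for the remaining $(g,n)$.

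\subsection{Conventions}
We work with stacks over $\mathbb{C}$, use rational coefficients, and omit Tate twists. The rings $R^*$ are subrings of the Chow rings. A class \emph{vanishes on a boundary divisor} if its pull-back under the gluing map is zero. We write $\cC_g^n$ for the $n$-th fiber power of the universal curve over $\M_g$, with cotangent classes $K_i$ and diagonals $\Delta_{ij}$. The local system of the first cohomology groups of curves, or of abelian varieties, is denoted by $\VV$. We use the theory of weights~\cite{Del} and the hard Lefschetz theorem and Hodge--Riemann relations for intersection cohomology~\cite{Sai}. For stacks these are obtained by taking invariants on a finite Galois cover.

\section{A relation for the double ramification cycles}

Let $g\geq5$. For $a\in\mathbb{Z}^n$ with $\sum a_i=0$, let $\DR(a)\in H^{2g}(\cC^n_g)$ be the pull-back of the zero section of the universal Jacobian by the section $\mathcal{O}(\sum a_ix_i)$. Hain's formula~\cite{Hai} states that
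\begin{align}\label{eq:Hain}
\DR(a)=\frac{\theta(a)^g}{g!},\qquad \theta(a)=\frac12\sum_i a_i^2K_i-\sum_{i<j}a_ia_j\Delta_{ij}.
\end{align}
The restriction of $\DR(a)$ to $\Delta_{ij}$ is $\DR(a^{ij})$, where $a^{ij}$ is obtained by replacing the two entries $a_i,a_j$ with their sum. We write $\langle X\rangle_a$ for the push-forward of $X\cdot\DR(a)$ to $\M_g$, and we set
\begin{align}
P(a,b,c)=\langle1\rangle_{(a,b,c)}\in H^{2g-6}(\M_g).
\end{align}
By \eqref{eq:Hain}, this is a symmetric homogeneous polynomial of degree $2g$ on the plane $a+b+c=0$. It vanishes at $c=0$, since $\DR(a,-a,0)$ is pulled back from $\cC^2_g$.

\begin{prop}\label{prop:P}
Let $p_k=a^k+b^k+c^k$. There is a class $q\in H^{2g-6}(\M_g)$ such that
\begin{align}\label{eq:P}
P(a,b,c)=q\cdot\Big(\frac{2p_{2g+3}}{abc}-(2g+3)\,p_{2g}\Big).
\end{align}
\end{prop}

\begin{proof}
Write $X\equiv X'$ if $(X-X')\DR(a)=0$. The class $\DR(a)$ is supported on the locus over which $\mathcal{O}(\sum a_ix_i)$ is the pull-back of a line bundle from the base. Let $\eta$ be the first Chern class of this bundle. Restriction to the $i$-th section gives
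\begin{align}\label{eq:K}
a_iK_i\equiv \sum_{l\neq i}a_l\Delta_{il}-\eta.
\end{align}
If we multiply $c_1(\mathcal{O}(\sum a_ix_i))$ by the relative canonical class or by its square and integrate over the curve, we get
\begin{align}\label{eq:kappa}
\sum_i a_iK_i\equiv(2g-2)\eta,\qquad \sum_i a_iK_i^2\equiv\kappa_1\eta.
\end{align}
The sum of \eqref{eq:K} over $i$ then shows that
\begin{align}\label{eq:eta}
(2g-2+n)\,\eta\equiv\sum_{i<j}(a_i+a_j)\Delta_{ij}.
\end{align}
Equations \eqref{eq:K} and \eqref{eq:eta} are the version on $\cC^n_g$ of \cite[Theorem 4]{BSSZ}. By its definition, $\eta$ is compatible with restriction to the diagonals. For four points we put
\begin{align}\label{eq:EQ}
E(a)=\langle\eta\rangle_a=\frac1{2g+2}\sum_{i<j}(a_i+a_j)P(a^{ij}),\qquad Q(a)=\Big\langle\kappa_1+\sum_iK_i\Big\rangle_a.
\end{align}
For five points we use two kinds of sums over the partitions of the index set into three blocks:
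\begin{itemize}
\item $\sum_{311}$ runs over the partitions with blocks of sizes $3,1,1$, and $b,c,d$ are the sums of the $a_i$ over the blocks;
\item $\sum_{221}$ runs over the partitions with blocks of sizes $2,2,1$, and the block sums are $b,b',e$.
\end{itemize}

\emph{Step 1: the shape of $Q$.} We claim that there is a homogeneous polynomial $\varphi(b;c,d)$ of degree $2g$, symmetric in $c$ and $d$, such that
\begin{align}\label{eq:Qshape}
Q(a)=\sum_{i<j}\varphi(a_i+a_j;a_k,a_l),\qquad \{i,j,k,l\}=\{1,2,3,4\}.
\end{align}
Let $a_1,\dots,a_4$ be free variables and $t=-\sum a_i$. Let $\mathcal{S}$ be the sum of the kernels of the operators $\partial_{ij}=\partial/\partial a_i-\partial/\partial a_j$ on the space of polynomials. This space is the tensor product of $\QQ[t]$ and the space of polynomials in the differences $a_i-a_j$, and the $\partial_{ij}$ act only on the second factor. Hence $tF\in\mathcal{S}$ if and only if $F\in\mathcal{S}$.

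Add a point $x_0$ of weight $t$, and let $F=\langle K_0^2+\sum_lK_0\Delta_{0l}\rangle_{(t,a)}$, so that $F|_{t=0}=Q$. We apply \eqref{eq:K} to $tK_0$, and then to $(a_l+t)K_0$ on $\Delta_{0l}$. With $\epsilon_l$ the standard basis vectors, this gives
\begin{align}
tF&=\sum_{i<j}(a_i+a_j)P(a_i+a_j+t,a_k,a_l)-\sum_lE(a+t\epsilon_l)-\langle K_0\eta\rangle_{(t,a)},\\
t\langle K_0\eta\rangle_{(t,a)}&=\sum_la_lE(a+t\epsilon_l)-\langle\eta^2\rangle_{(t,a)}.
\end{align}
The two sums in the first line lie in $\mathcal{S}$ by \eqref{eq:EQ}. So does the sum in the second line, because the $(i,j)$-th term of $E$ takes the same value at $a+t\epsilon_i$ and at $a+t\epsilon_j$. Two applications of \eqref{eq:eta} show that $\langle\eta^2\rangle$ is a constant multiple of $\sum_{311}b^2P(b,c,d)+\sum_{221}bb'P(b,b',e)$. In each of these partitions some block contains two of the indices $1,\dots,4$, so $\langle\eta^2\rangle\in\mathcal{S}$. Thus $F\in\mathcal{S}$. We obtain \eqref{eq:Qshape} by setting $t=0$ and symmetrizing.

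\emph{Step 2: a functional equation.} Now take five points, and let $S=\sum_{i<j}(a_i+a_j)K_i\Delta_{ij}$. Multiply \eqref{eq:K} by $K_i$, sum over $i$, and use \eqref{eq:kappa}. The result is $(\kappa_1+\sum K_i)\eta\equiv S$. We expand $\eta$ by \eqref{eq:eta}, and then evaluate $\langle S\rangle$ by \eqref{eq:K} on each diagonal:
\begin{align}
\sum_{i<j}(a_i+a_j)Q(a^{ij})=(2g+2)\langle S\rangle_a=(2g-1)\sum_{311}bP(b,c,d)+\sum_{221}eP(b,b',e).
\end{align}
By \eqref{eq:Qshape}, this is the equation
\begin{align}\label{eq:functional}
\sum_{221}A(b,b';e)+\sum_{311}B(b;c,d)=0
\end{align}
for the following polynomials of degree $N=2g+1$:
\begin{align*}
A(b,b';e)&=b\,\varphi(b';b,e)+b'\varphi(b;b',e)-eP(b,b',e),\\
B(b;c,d)&=2b\,\varphi(b;c,d)-(2g-1)\,bP(b,c,d).
\end{align*}
Eliminating $\varphi$, we recover $P$ from $A$ and $B$:
\begin{align}\label{eq:elimination}
(2g+1)\,bb'e\,P(b,b',e)=b^2B(b';b,e)+b'^2B(b;b',e)-2bb'A(b,b';e).
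\end{align}

\emph{Step 3: the solution.} Fix a partition into three blocks. The product of the $\partial_{ij}$ over all pairs separated by this partition annihilates every other term of \eqref{eq:functional}, and therefore also the chosen one. For a block sum $\ell$, let $X_\ell$ be the difference of the partial derivatives in the other two block sums. We get
\begin{align}
X_b^2X_{b'}^2X_e^4A=0,\qquad X_bX_c^3X_d^3B=0.
\end{align}
On polynomials, the kernel of a product of coprime homogeneous operators with constant coefficients is the sum of their kernels. (This is dual to the identity $(f)\cap(f')=(ff')$ for coprime $f,f'$.) Taking the symmetries of $A$ and $B$ into account, we can write
\begin{align*}
A&=e^{N-2}\big(\rho\,(b-b')^2+\rho'e^2\big)+b^{N-1}v(b,e)+b'^{N-1}v(b',e),\\
B&=\rho''b^N+d^{N-2}u(c,d)+c^{N-2}u(d,c),
\end{align*}
with constants $\rho,\rho',\rho''$, a linear form $v$, and a quadratic form $u$. Let $\mu$ be the coefficient of $c^2$ in $u(c,d)$.

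Substitute these expressions in \eqref{eq:functional} and apply $\prod_{i=1}^4\partial_{i5}^2$. This operator annihilates any power of $a_i+a_j$ times a linear form. For $l\neq5$ it also annihilates any power of $a_l$ times a quadratic form. So only the terms with the factor $a_5^{N-2}$ contribute. In the coordinates $a_5$ and $y_l=a_l+a_5/4$, where $y_1+\dots+y_4=0$, their part of degree two in $y$ is $(\mu+4\rho)\,a_5^{N-2}\sum y_l^2$. Modulo terms of lower degree in $y$, the operator acts as the eighth derivative in $a_5$. Since $N-2\geq 8$, we conclude that $\mu+4\rho=0$.

On the right-hand side of \eqref{eq:elimination}, the terms with the factor $e^{N-2}$ add up to $e^{N-2}$ times a quartic form. At $e=0$ this form equals $(2\mu+8\rho)b^4=0$, so these terms are annihilated by $X_e^4$. Each of the other terms is annihilated by $X_b^4$ or by $X_{b'}^4$. A form of degree $2g+3$ that is annihilated by $X_e^4$ and symmetric in $b,b'$ is a combination of $e^{2g+3}$ and $e^{2g+1}bb'$. Therefore, averaging \eqref{eq:elimination} over $S_3$, we find
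\begin{align}
abc\,P(a,b,c)=q_0\,p_{2g+3}+q_1\,abc\,p_{2g}.
\end{align}
Finally, $P(a,-a,0)=0$ gives $(2g+3)q_0+2q_1=0$, which proves \eqref{eq:P}.
\end{proof}

Let $\mathcal{T}_g\subset\M_g$ be the closed locus of curves that have a pencil of degree at most $3$.

\begin{prop}\label{prop:trigonal}
For $g\geq5$, the class $\kappa_1^{g-3}$ vanishes in $H^*(\M_g\setminus\mathcal{T}_g)$.
\end{prop}

\begin{proof}
Take $n=2g-3$ and $a_2,\dots,a_n>0$. The push-forward of $\DR(a)$ that forgets the last $g$ points is the degree of a surjective map $C^g\to\mathrm{Jac}(C)$, which is a positive number. Thus $\kappa_1^{g-3}$ is a multiple of $\langle K_1^2\cdots K^2_{g-3}\rangle_a$. No proper nonempty subset of the $a_i$ has sum zero. So \eqref{eq:K} and \eqref{eq:eta} allow us to trade the $2g-6$ factors $K_i$ for diagonals, one at a time. Three points remain, and hence $\kappa_1^{g-3}$ is a multiple of $q$.

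By \eqref{eq:P},
\begin{align}
P(1,2,-3)-P(1,1,-2)=q\cdot\Big((6-2g)\,9^g-\tfrac{32}3\,4^g+2g+\tfrac{14}3\Big),
\end{align}
and the number in the brackets is negative. It remains to show that $\DR(1,2,-3)=\DR(1,1,-2)$ over $\M_g\setminus\mathcal{T}_g$.

Over this open set, both sections of the Jacobian vanish only on the small diagonal. Near the small diagonal they are the exponentials of the sections $s_b=\int_{x_3}^{x_1}+\,b\int_{x_3}^{x_2}$ of the dual Hodge bundle, for $b=2$ and $b=1$. Since the curve is not hyperelliptic, it has holomorphic forms $dz$ and $(z+O(z^2))dz$ in a suitable coordinate $z$ centered at $x_3$. If $s_b=0$, then $z_1+bz_2=0$ and $b(b+1)z_2^2=O(z_2^3)$. Hence the small diagonal has a neighborhood in which it is the whole zero set of $s_b$, for all real $b\in[1,2]$. By homotopy invariance, the Euler classes localized by $s_1$ and by $s_2$ coincide.
\end{proof}

\section{Cohomology classes that vanish on the boundary}

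Proposition~\ref{prop:trigonal} enters through the following form of the weak Lefschetz theorem.

\begin{prop}\label{prop:Lefschetz}
Let $g\geq 2$ and $k\leq 3g-3$. Let $\LL$ be $\QQ$ or $\VV$, of weight $s=0$ or $s=1$ respectively. Let $Z\subset\M_g$ be a closed subset such that $\kappa_1^{3g-3-k}=0$ in $H^*(\M_g\setminus Z)$. Then the restriction map
\begin{align}
\gr^W_{k+s}H^k_c(\M_g,\LL)\to\gr^W_{k+s}H^k_c(Z,\LL)
\end{align}
is injective.
\end{prop}

\begin{proof}
The kernel of $H^k_c(\M_g,\LL)\to IH^k(\oM_g,\LL)$ comes from the cohomology of degree $k-1$ of the boundary with coefficients in the intersection complex, so it has weights less than $k+s$. Thus $\gr^W_{k+s}H^k_c(\M_g,\LL)$ embeds in $IH^k(\oM_g,\LL)$. The class $\kappa_1$ is ample~\cite{CH}, so multiplication by $\kappa_1^{3g-3-k}$ is injective on this group by the hard Lefschetz theorem. But a class that restricts to zero on $Z$ comes from $H^k_c(\M_g\setminus Z,\LL)$, which is annihilated by $\kappa_1^{3g-3-k}$.
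\end{proof}

\begin{prop}\label{prop:injective}
Let $g\geq1$, $(g,n)\neq(1,1)$, and $k\leq 2g$. If a class in $H^k(\oM_{g,n})$ vanishes on all boundary divisors, then it is zero.
\end{prop}

\begin{proof}
By \cite{Del}, such classes form the space $\gr^W_kH^k_c(\M_{g,n})$. The space $\M_{1,n}$ is affine of dimension $n$, so in genus one only the case $n=k=2$ has to be checked. It follows from Poincar\'e duality, since $H^2(\oM_{1,2})$ is spanned by the boundary divisors.

Let $g\geq2$. The group $H^{k-1}_c(\cC^n_g\setminus\M_{g,n})$ has weights less than $k$, so our space embeds in $\gr^W_kH^k_c(\cC^n_g)$. The virtual cohomological dimension of $\M_g$ is $4g-5$~\cite{Har}. Hence $H^j_c(\M_g,\LL)=0$ for $j<2g-1$ and every local system $\LL$. By the Leray spectral sequence, it suffices to show that the following groups vanish:
\begin{align}\label{eq:three}
\gr^W_{2g-1}H^{2g-1}_c(\M_g),\qquad \gr^W_{2g}H^{2g-1}_c(\M_g,\VV),\qquad \gr^W_{2g}H^{2g}_c(\M_g).
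\end{align}

The class $\kappa_1^{g-2}$ is a multiple of the class of the hyperelliptic locus $\mathcal{H}_g$~\cite{Loo95}. So Proposition~\ref{prop:Lefschetz} applies to the first two groups with $Z=\mathcal{H}_g$. The stack $\mathcal{H}_g$ is smooth and has the rational cohomology of a point, so $H^j_c(\mathcal{H}_g)=0$ for $j\neq 4g-2$. Also $H^*_c(\mathcal{H}_g,\VV)=0$, because the hyperelliptic involution acts on $\VV$ by $-1$. Thus the first two groups vanish.

The third group is dual to $W_{4g-6}H^{4g-6}(\M_g)$. It vanishes for $g\leq4$, since $H^2(\M_2)=0$, the group $H^6(\M_3)$ has weight $12$~\cite{Loo93}, and $H^{10}(\M_4)=0$~\cite{Tom}. For $g\geq5$ it embeds in $\gr^W_{2g}H^{2g}_c(\mathcal{T}_g)$ by Propositions~\ref{prop:trigonal} and~\ref{prop:Lefschetz}. As $H^{2g}_c(\mathcal{H}_g)=0$, we only have to treat $\mathcal{T}^\circ_g=\mathcal{T}_g\setminus\mathcal{H}_g$. This is the Hurwitz space of triple covers of the line, of dimension $2g+1$.

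The dual of $\gr^W_{2g}H^{2g}_c(\mathcal{T}^\circ_g)$ is the lowest weight part $W_{-2g}H^{BM}_{2g}(\mathcal{T}^\circ_g)$ of the Borel--Moore homology. Each Maroni stratum of $\mathcal{T}^\circ_g$ parametrizes the smooth curves in a linear system on a Hirzebruch surface. It is the quotient of an open subset of a vector space by a linear algebraic group $G$, so its lowest weight cohomology is a quotient of $H^*(BG)$ and is algebraic. By the excision sequence, $W_{-2g}H^{BM}_{2g}(\mathcal{T}^\circ_g)$ is spanned by algebraic cycles of dimension $g$, that is, of codimension $g+1$. But the Chow groups of $\mathcal{T}^\circ_g$ vanish in codimension at least $3$~\cite[Theorem 1.1]{CL}.
\end{proof}

\section{A tautological class in genus two}

In this section $m\geq10$ is even and $n=2m$. We identify $\M_2^{\ct}$ with $\cA_2$. The complement of $\M_2$ is a smooth divisor, and $\nu\colon\cA_1\times\cA_1\to\cA_2$ is an \'etale double cover of it. Let $\WW\subset\VV^{\otimes n}$ be the local system of traceless tensors, and let $\pr$ be the equivariant projection onto $\WW$.

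Let $Y$ be the stack of pairs $(A,\sigma)$, where $\sigma\neq\pm1$ is an involution of a principally polarized abelian surface $A$, and $A$ is not the direct product of the two elliptic curves on which $\sigma$ acts by $1$ and by $-1$. It is a smooth irreducible surface, finite over $\cA_2$, and it has a finite cover by a product of two open modular curves. Over $\M_2$ it parametrizes curves with a bielliptic involution. We view $\sigma$ as a flat section of $\VV\otimes\VV$ on $Y$, and we let
\begin{align}
\beta\in H^2(\cA_2,\WW)
\end{align}
be the push-forward of $\pr(\sigma^{\otimes m})\in H^0(Y,\WW)$.

\begin{prop}\label{prop:y}
There is a class $y\in H^4_c(\M_2,\WW)$ that pairs nontrivially with $\beta$ and maps to zero in $H^4(\cA_2,\WW)$.
\end{prop}

\begin{proof}
We first show that $\nu^*\beta\neq0$. As in \cite{GP,vZ,ACC}, the reason is that the bielliptic locus restricts to a diagonal. An involution of a polarized product $E\times E'$ defines a point of $Y$ exactly when it exchanges the factors. Therefore $\nu^*\beta$ is a positive multiple of the push-forward of $\pr(\sigma^{\otimes m})$ from the diagonal $\cA_1\to\cA_1\times\cA_1$.

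The tensor $\sigma$ lies in the traceless part $U$ of $\Lambda^2\VV$, which is a five-dimensional quadratic space. On $\Sym^mU$ the map $\pr$ is the projection onto the harmonic polynomials. So $\pr(\sigma^{\otimes m})$ is the zonal harmonic with axis $\sigma$, given by the Gegenbauer polynomial $C^{(3/2)}_m$. On $\cA_1\times\cA_1$ we have $U=\QQ\oplus(\VV\boxtimes\VV)$, and $\sigma$ is a non-isotropic vector in the second summand. We restrict the zonal harmonic to this four-dimensional summand. Gegenbauer's connection formula \cite[(18.18.16)]{NIST} gives
\begin{align}
C^{(3/2)}_m=\sum_{i=0}^{m/2}(m-2i+1)\frac{(3/2)_{m-i}\,(1/2)_i}{(2)_{m-i}\,i!}\,C^{(1)}_{m-2i}.
\end{align}
All coefficients are positive, so the harmonic component of degree $10$ is nonzero. It is a flat section of $\Sym^{10}\VV\boxtimes\Sym^{10}\VV$ along the diagonal, hence a nonzero multiple of the identity. The push-forward of the identity, viewed as a correspondence, is the natural map $H^1_c(\cA_1,\Sym^{10}\VV)\to H^1(\cA_1,\Sym^{10}\VV)$. This map is nonzero by the Eichler--Shimura theorem, as there is a cusp form of weight $12$. Thus $\nu^*\beta\neq0$.

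Since $H^2(\cA_1\times\cA_1)=0$, the self-intersection formula gives $\nu^*\nu_*=0$. So $\beta$ is not in the image of $\nu_*$, that is, its restriction to $\M_2$ is nonzero. By Poincar\'e duality, some $y_0\in H^4_c(\M_2,\WW)$ pairs nontrivially with $\beta$.

Next we correct $y_0$. Consider the intersection cohomology of the Satake compactification of $\cA_2$ with coefficients in $\WW$. The class $\lambda_1$ is ample on this space. Since $\WW$ has no invariants, $IH^0=0$, and all of $IH^2$ is primitive. By the Hodge--Riemann relations, the form $\int\lambda_1xx'$ is nondegenerate on the image of $H^2_c(\cA_2,\WW)$ in $IH^2$, which is a Hodge substructure. The pairing with $y_0$ factors through this image. Hence there is $x\in H^2_c(\cA_2,\WW)$ such that
\begin{align}
y_1=y_0-\lambda_1x\in H^4_c(\cA_2,\WW)
\end{align}
is orthogonal to $H^2_c(\cA_2,\WW)$. This means that $y_1$ maps to zero in $H^4(\cA_2,\WW)$.

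The class $\lambda_1$ vanishes on a product of open modular curves, so it vanishes on $Y$ and on $\cA_1\times\cA_1$. The first vanishing shows that $y_1$ and $y_0$ have the same pairing with $\beta$. The second shows that $\nu^*y_1=0$, so $y_1$ lifts to a class $y\in H^4_c(\M_2,\WW)$.
\end{proof}

Let $j\colon\oM_{2,2m}\to\oM_{m+2}$ be the map that glues $x_{2i-1}$ to $x_{2i}$ for all $i$. Let $\overline{\mathcal{B}}\subset\oM_{m+2}$ be the closure of the bielliptic locus. It has codimension $m+1$.

\begin{prop}\label{prop:w}
There is a class $w\in R^{m+2}(\oM_{2,2m})$ with the following properties in the Chow ring: it vanishes on all boundary divisors, $\psi_iw=0$ for all $i$, and $\int w\cdot j^*[\overline{\mathcal{B}}]\neq0$.
\end{prop}

\begin{proof}
\emph{Step 1: a class in $R^*_c(\M^{\rt}_{2,n})$.} Let $\iota$ be the hyperelliptic involution. The part of $H^*(\cC^n_2)$ that is anti-invariant under $\iota$ in each factor is $H^{*-n}(\M_2,\VV^{\otimes n})$, and the same holds with compact supports. So we may view $y$ as a class in $H^{n+4}_c(\cC^n_2)$. Pull it back by $r\colon\M^{\rt}_{2,n}\to\cC_2^n$ and extend it by zero to a class $\bar y\in H^{n+4}(\oM_{2,n})$.

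We claim that $\bar y$ restricts to zero on $\M^{\ct}_{2,n}$. Let $\mathcal{J}\to\cA_2$ be the universal abelian surface. The twists of multidegree zero of the bundles $\omega^{-1}(2x_i)$ define a proper map $f\colon\M^{\ct}_{2,n}\to\mathcal{J}^n$. Over $\M_2$ it factors through $\cC^n_2$ and takes $\iota$ to the inversion. The derived push-forward of $\QQ$ from $\mathcal{J}^n$ contains $\VV^{\otimes n}[-n]$ as a direct summand, anti-invariant under each of the $n$ inversions. So $y$ defines a compactly supported class on $\mathcal{J}^n|_{\M_2}$, whose pull-back by $f$ is $2^nr^*y$. Its image in $H^*(\mathcal{J}^n)$ is zero by Proposition~\ref{prop:y}, and the claim follows.

Consequently, $\bar y$ is the push-forward of a class of even degree on $\oM_{1,n+2}$~\cite{Del}. By \cite{Pet14}, the cycle map identifies the tautological ring of $\oM_{1,l}$ with its even cohomology, for every $l$. So $\bar y$ is the class of some $w_0\in R^{m+2}(\oM_{2,n})$. The pull-backs of $w_0$ to $\oM_{1,n+2}$ and to the divisors $\oM_{1,l}\times\oM_{1,l'}$ are homologically trivial. They are tautological, with a tautological K\"unneth decomposition in the second case~\cite[Appendix A]{GP}. So they vanish in the Chow ring, again by \cite{Pet14}. Thus $w_0\in R^*_c(\M^{\rt}_{2,n})$.

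\emph{Step 2: removing the rational tails.} We apply a tautological projector, as in~\cite{PTY}. By \cite{Tav}, restriction to a fiber is an isomorphism $R^*(\cC_2^l)\cong H^*(C^l)^{\mathrm{Sp}_4}$ for every $l$. Let $\Gamma\in R^n(\cC^{2n}_2)$ correspond to the orthogonal projection of $H^*(C^n)$ onto the traceless tensors in $H^1(C)^{\otimes n}$. The graph of $\iota$ has class $K_1+K_2-\Delta_{12}$, so the involutions preserve the tautological ring. The following properties can therefore be checked on a fiber, where they are clear:
\begin{itemize}
\item $K_i\Gamma=0$ for all $i$, and $\Gamma$ is anti-invariant under $\iota$ in each factor;
\item $\Gamma$ restricts to zero on $\{x_i=x_l\}$, and hence on $\{x_i=\iota x_l\}$, if $i\neq l$ are both among the first $n$ or both among the last $n$ indices.
\end{itemize}
As a correspondence, $\Gamma$ acts on $H^*(\cC^n_2)$ as the projection onto $H^{*-n}(\M_2,\WW)$.

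Extend the pull-back of $\Gamma$ to a class $\overline\Gamma\in R^n(\oM_{2,2n})$. Let $\pi_1,\pi_2\colon\oM_{2,2n}\to\oM_{2,n}$ retain the first and the last $n$ points, respectively, and set
\begin{align}
w=\pi_{2*}\big(\overline\Gamma\cdot\pi_1^*w_0\big)\in R^{m+2}(\oM_{2,n}).
\end{align}
The class $\pi_1^*w_0$ vanishes on all divisors that lie over the boundary of $\oM_2$. By excision, it annihilates every Chow class that is zero over $\M_2$, both on $\oM_{2,2n}$ and on its divisors of rational tails. Hence $\overline\Gamma\cdot\pi_1^*w_0$ also vanishes on each divisor whose rational tail carries at least two of the last $n$ points. It is moreover annihilated by the classes $K_i$, extended as pull-backs from $\oM_{2,1}$.

The map $\pi_2$ is flat, and the preimage of a boundary divisor is a union of divisors of the two types just considered. So $w$ vanishes on all boundary divisors, and $K_iw=0$. Since $\psi_i-K_i$ is a sum of boundary divisors, $\psi_iw=0$.

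\emph{Step 3: the intersection number.} By the projection formula,
\begin{align}\label{eq:pairing}
\int_{\oM_{2,n}}w\cdot j^*[\overline{\mathcal{B}}]=\int_{\cC^n_2}y\cdot\Gamma\big(r_*j^*[\overline{\mathcal{B}}]\big).
\end{align}
Let $(C,x_1,\dots,x_n)\in\M_{2,n}$ be a point of $j^{-1}(\overline{\mathcal{B}})$. The glued curve has an involution with quotient of arithmetic genus one. It lifts to an involution $\sigma\neq1$ of $C$ that permutes the marked points. There are two cases:
\begin{itemize}
\item $\sigma=\iota$. Since $n>6$, we have $x_i=\iota x_l$ for some $i\neq l$.
\item $C/\sigma$ has genus one. Then the quotient of the glued curve is smooth, so $x_{2i}=\sigma x_{2i-1}$ for all $i$.
\end{itemize}
The curves with a bielliptic involution and $m$ conjugate pairs form an irreducible locus $Z\subset\cC^n_2$ of the expected codimension $m+1$. Its part in $\M_{2,n}$ does lie in $j^{-1}(\overline{\mathcal{B}})$: the glued curve is a double cover of $C/\sigma$ whose branch divisor has $m$ double points, and this divisor moves to a reduced one. Thus $r_*j^*[\overline{\mathcal{B}}]$ is a positive multiple of $[Z]$ plus a cycle supported on the loci $\{x_i=x_l\}$ and $\{x_i=\iota x_l\}$. The latter cycle is annihilated by $\Gamma$. The component of the graph of $\sigma$ in $H^1\otimes H^1$ is $\sigma$, so $\Gamma([Z])$ is a nonzero multiple of $\beta|_{\M_2}$. Hence \eqref{eq:pairing} is nonzero by Proposition~\ref{prop:y}.
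\end{proof}

\section{Uniqueness of the socle evaluations}

We can now deduce both results from Propositions~\ref{prop:injective} and~\ref{prop:w}.

\begin{cor}\label{cor:ct}
Equation~\eqref{eq:main} holds for all $g\geq1$ and $n\geq0$ with $2g-2+n>0$. In particular, \eqref{eq:ct} holds in cohomology. Dually, the image of $H^l(\oM_{g,n})\to H^l(\M^{\ct}_{g,n})$ is one-dimensional for $l=2(2g-3+n)$ and zero for larger $l$.
\end{cor}

\begin{proof}
Let $N^k_{g,n}$ be the kernel in \eqref{eq:main}, and put $N^k_{0,n}=H^k(\oM_{0,n})$. The statement is clear for $g=0$ and for $(g,n)=(1,1)$. For the other cases we use induction on $3g-3+n$, as in~\cite{AC}.

Let $\alpha\in N^k_{g,n}$ with $k\leq2g$. Its pull-back to a separating divisor $D=\oM_{g_1,n_1}\times\oM_{g_2,n_2}$ lies in $N^*_{g_1,n_1}\otimes N^*_{g_2,n_2}$. If $k<2g$, this pull-back vanishes by induction, and $\alpha=0$ by Proposition~\ref{prop:injective}.

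If $k=2g$, the pull-back is $c_D\,\lambda_{g_1}\otimes\lambda_{g_2}=c_D\,\lambda_g|_D$ for some $c_D\in\QQ$. We claim that $c_D$ does not depend on $D$. For $(g,n)=(2,0)$ there is only one $D$. Otherwise, attach $g$ varying elliptic tails to a fixed curve in $\oM_{0,g+n}$. This gives a family over $(\oM_{1,1})^g$ whose homology class $\tau$ is independent of the fixed curve, and $\int_\tau\lambda_g=24^{-g}$. For each $D$ we can choose the fixed curve so that the family factors through $D$. Hence $c_D=c:=24^g\int_\tau\alpha$. Now $\alpha-c\lambda_g$ vanishes on all boundary divisors, so it is zero by Proposition~\ref{prop:injective}.

Finally, the kernel of the restriction to $\M^{\ct}_{g,n}$ is the image of the push-forward from $\oM_{g-1,n+2}$~\cite{Del}. So the image of the restriction in degree $l$ is dual to $N^{6g-6+2n-l}_{g,n}$.
\end{proof}

\begin{cor}\label{cor:rt}
Let $g\geq11$.
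\begin{itemize}
\item If $n\geq2$, or if $g$ is even and $n\geq1$, then $R^{2g-1}_c(\M^{\rt}_{g,n})$ contains a class that is not proportional to $\lambda_g\lambda_{g-1}$, even in cohomology.
\item If $g$ is even and $n\geq0$, then $R^{2g-2}_c(\M^{\rt}_{g,n})$ contains a class that is nonzero in cohomology.
\end{itemize}
In particular, \eqref{eq:rt} is false in all these cases.
\end{cor}

\begin{proof}
Let $m\geq10$ be even, and let $j'\colon\oM_{2,2m}\to\oM_{m+1,2}$ glue all pairs of points but one. Consider the classes
\begin{align}
\gamma'=j'_*w\in R^{2m+1}(\oM_{m+1,2}),\qquad \gamma=j_*w\in R^{2m+2}(\oM_{m+2}).
\end{align}
We restrict them to a boundary divisor by the formula for the intersection of strata~\cite[Appendix A]{GP}. Every term involves either the restriction of $w$ to a boundary divisor or a product $\psi_iw$. By Proposition~\ref{prop:w}, both classes vanish on all boundary divisors. The class $\gamma$ is nonzero in cohomology, since $\int\gamma\cdot[\overline{\mathcal{B}}]\neq0$. It is a push-forward of $\gamma'$, so $\gamma'$ is nonzero in cohomology as well.

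Pull-back along a forgetful map is injective and preserves the ideals $R^*_c(\M^{\rt}_{g,n})$, so it suffices to treat the smallest $n$ in each case. For odd $g$ take $m=g-1$ and the class $\gamma'$, of degree $2g-1$. For even $g$ take $m=g-2$. Then $\gamma$ has degree $2g-2$. With $\pi\colon\oM_{g,1}\to\oM_g$, the class $\psi_1\pi^*\gamma$ has degree $2g-1$, and it is nonzero because its push-forward is $(2g-2)\gamma$.

All these classes are annihilated by $\lambda_{g-2}$, since $\lambda_i$ pulls back to zero on $\oM_{2,2m}$ for $i>2$. But $\lambda_g\lambda_{g-1}\lambda_{g-2}\neq0$ in $H^*(\oM_g)$~\cite{Fab99}. So none of them is proportional to $\lambda_g\lambda_{g-1}$.
\end{proof}

\end{document}
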